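\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\be}{\mathbf e}
\newcommand{\bp}{\mathbf p}
\newcommand{\bv}{\mathbf v}
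\newcommand{\bD}{\mathbf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}

\title{\textbf{Stable and almost sure infinite cascades for a half wave Schr\"odinger equation on the cylinder}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study small decaying solutions of the defocusing equation
\[
(i\partial_t+\partial_x^2-|D_y|)U=|U|^2U
\]
on $\R_x\times\T_y$, and we prove that polynomial growth of Sobolev norms is their typical behavior. For every $s>1$, there is an open and dense set of small data whose solutions satisfy $\|U(t)\|_{L^2_xH^s_y}\ge t^\delta$ for some $\delta>0$ and all large $t$. The same conclusion holds almost surely for small Gaussian data of any prescribed finite regularity. On an open set of data of size $\eps$, the exponent has the largest possible order $\eps^2$. We also construct solutions which grow polynomially for all $s>\frac12$. This answers a question of X.~Chen on the existence of solutions on the cylinder whose Sobolev norms tend to infinity. The growth is driven by the zero Fourier mode in $y$. It takes place on a set of codimension one for the resonant system, and a typical solution crosses this set as the frequency in $x$ varies.
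\end{abstract}

\tableofcontents

\section{Introduction}
The subject of this paper is the half wave Schr\"odinger equation on the cylinder,
\begin{equation}\label{eq}
(i\partial_t+\cA)U=|U|^2U,\qquad \cA:=\partial_x^2-|D_y|,\qquad (x,y)\in\R\times\T .
\end{equation}
Its flow conserves the mass $\|U\|_{L^2}^2$ and the Hamiltonian
\[
\frac12\|\partial_xU\|_{L^2}^2+\frac12\big\||D_y|^{1/2}U\big\|_{L^2}^2+\frac14\|U\|_{L^4}^4 .
\]
Solutions are therefore bounded in $H^1_xL^2_y\cap L^2_xH^{1/2}_y$, and growth of the $L^2_xH^s_y$ norm with $s>\frac12$ expresses a transfer of energy to high frequencies. We say that a global solution has a \emph{polynomial cascade in $L^2_xH^s_y$} if there is $\delta>0$ such that
\begin{equation}\label{cascade}
\|U(t)\|_{L^2_xH^s_y}\ge t^{\delta}\qquad\text{for all sufficiently large }t .
\end{equation}
Bourgain \cite{B00} asked whether Sobolev norms of solutions to Hamiltonian equations such as the cubic Schr\"odinger equation can be unbounded. Several examples are now known. The theory of weak turbulence suggests more, namely that the transfer should be seen for typical data. We prove this for small solutions of \eqref{eq}, both in the topological and in the probabilistic sense.

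\begin{remark}
All our theorems also hold for the focusing sign. The estimates on \eqref{eq} do not use the sign, and the two resonant systems are exchanged by conjugating the Fourier coefficients in $y$.
\end{remark}

\subsection{Some previous results}
\subsubsection{The cubic Szeg\H o equation and its perturbations}
G\'erard and Grellier introduced the cubic Szeg\H o equation $i\partial_tu=\Pi(|u|^2u)$ and found its Lax pairs \cite{GG10,GG12}. On the circle, they proved that Baire generic smooth data have superpolynomially large Sobolev norms along one sequence of times, and return to their initial value along another \cite{GG17}. On the line, unbounded orbits are Baire generic by a theorem of G\'erard and Pushnitski \cite{GP}.

Xu \cite{X14} discovered that a linear term acting on the zero mode preserves one of the Lax pairs and creates exponentially growing solutions. Thirouin \cite{T} found exponential growth for a quadratic Szeg\H o equation. An open set of unbounded orbits is known for a damped Szeg\H o equation \cite{GG20}, which is not Hamiltonian.

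\subsubsection{The half wave equation and the Schr\"odinger equation}
For the cubic Schr\"odinger equation, large finite growth on $\T^2$ is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Hani \cite{H} obtained unbounded orbits for the resonant system, and Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} for the equation on $\R\times\T^d$, $2\le d\le4$. Recently, X.~Chen constructed solutions on $\T^2$ whose $H^s$ norm tends to infinity \cite{C26b}, and solutions of the half wave equation on the circle whose $H^s$ norms grow exponentially for $\frac12<s<\frac32$ \cite{C26a}. These works produce carefully prepared solutions, and they do not assert that the growth survives a perturbation of the data.

\subsubsection{The half wave Schr\"odinger equation on the cylinder and on the plane}
Xu \cite{X17} proved modified scattering for small decaying solutions of \eqref{eq} under the assumption
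\begin{equation}\label{odd}
U_0(x,y+\pi)=-U_0(x,y),
\end{equation}
which removes the zero mode and decouples the resonant system into two Szeg\H o equations. She deduced the following result.

\begin{theorem}[\cite{X17}, Corollary 5.1]\label{thXu}
There are arbitrarily small data for \eqref{eq} such that
$\limsup_{t\to\infty}(\log t)^{-M}\|U(t)\|_{L^2_xH^s_y}=\infty$ for all $s>\frac12$ and $M\ge0$.
\end{theorem}

On the plane $\R\times\R$, X.~Chen \cite{C23} constructed modified wave operators, and small solutions with $\|U(t)\|_{L^2_xH^1_y}\simeq\log t$. He asked whether the Sobolev norms of a solution on the cylinder can tend to infinity. He also expected, on the plane, that growth occurs for a dense set of data in a suitable Banach space.

\subsection{Our main results}
For an integer $N\ge0$ and a function $f$ on $\R\times\T$, set
\[
\|f\|_{\Sigma^N}:=\|f\|_{H^N}+\|\jb x^Nf\|_{L^2}.
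\]
The Fourier transform in $x$, denoted $f\mapsto\widehat f(\xi,y)$, is an isomorphism of $\Sigma^N$. The \emph{profile} of a solution $U$ is $V(t):=\big(e^{-it\cA}U(t)\big)^{\wedge}$. The resonant system of \eqref{eq} is
\begin{equation}\label{res}
i\partial_\tau u=\cR(u),\qquad \cR(u):=\frac1{2\pi}\int_0^{2\pi}e^{it|D_y|}\Big(\big|e^{-it|D_y|}u\big|^2e^{-it|D_y|}u\Big)\,dt .
\end{equation}
It is an equation on $\T_y$. For functions of $(\xi,y)$, the variable $\xi$ is a parameter.

Our first result is a modified scattering theorem without the assumption \eqref{odd}.

\begin{theorem}\label{thA}
There is $\eps_0>0$ such that, if $\eps:=\|U_0\|_{\Sigma^3}<\eps_0$, then the solution of \eqref{eq} with $U(0)=U_0$ exists for all $t\ge0$ and satisfies, for every $N\ge3$,
\begin{equation}\label{decay}
\|U(t)\|_{L^\infty}\le C\eps(1+t)^{-1/2},\qquad \|V(t)\|_{\Sigma^N}\le C_N\|U_0\|_{\Sigma^N}(1+t)^{C_N\eps^2}.
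\end{equation}
Moreover, there is a solution $G\in C^1([0,\infty);H^2(\R\times\T))$ of \eqref{res} such that
\begin{equation}\label{scat}
\|V(t)-G(\tfrac12\log t)\|_{H^2}\le C\eps^3t^{-1/4},\qquad t\ge1 .
\end{equation}
\end{theorem}

The next two theorems are the main results of the paper.

\begin{theorem}[Open and dense cascades]\label{thB}
For every $N\ge3$ there is $\eps_N\in(0,\eps_0]$ such that the following holds for every $s>1$.
\begin{enumerate}
\item[(i)] The set $\{U_0\in\Sigma^N:\|U_0\|_{\Sigma^3}<\eps_N\}$ contains a subset, open and dense for the $\Sigma^N$ topology, on which every solution has a polynomial cascade in $L^2_xH^s_y$.
\item[(ii)] There is $c_s>0$ such that, for every sufficiently small $\eps>0$, \eqref{cascade} holds with $\delta=c_s\eps^2$ on a nonempty open subset of $\{U_0\in\Sigma^N:\|U_0\|_{\Sigma^3}<\eps\}$.
\end{enumerate}
\end{theorem}

By \eqref{decay}, the order $\eps^2$ in (ii) is optimal for $s\le N$.

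For random data we use the Wiener randomization \cite{BOP,LM}. Fix $\psi\in C_c^\infty(-1,1)$ with $\psi\ge0$ and $\sum_{n\in\Z}\psi(\xi-n)=1$. Fix $\alpha>\frac72$ and a rapidly decreasing sequence $(c_k)_{k\in\Z}$ of nonzero numbers. With independent standard complex Gaussian variables $g_{n,k}$, define
\begin{equation}\label{random}
\widehat{U_0^\omega}(\xi,y):=\sum_{n,k\in\Z}g_{n,k}(\omega)\,\jb n^{-\alpha}c_k\,\psi(\xi-n)\,e^{iky}.
\end{equation}
Almost surely, $U_0^\omega$ is smooth in $y$ and belongs to $\Sigma^N$ for all $N<\alpha-\frac12$.

\begin{theorem}[Almost sure cascades]\label{thC}
There is $\eps_\alpha\in(0,\eps_0]$, depending only on $\alpha$, such that almost surely on the event $\{\|U_0^\omega\|_{\Sigma^3}<\eps_\alpha\}$, the solution with datum $U_0^\omega$ has a polynomial cascade in $L^2_xH^s_y$ for every $s>1$.
\end{theorem}

This event has positive probability, and its probability tends to one when $(c_k)$ is multiplied by a constant tending to zero. Finally, for particular solutions we cover the whole range of exponents in Theorem \ref{thXu}.

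\begin{theorem}\label{thD}
For every $N\ge3$ there are arbitrarily small $U_0\in\Sigma^N$ whose solution has a polynomial cascade in $L^2_xH^s_y$ for every $s>\frac12$.
\end{theorem}

\begin{remark}
Unlike a Baire generic statement on a limit superior, Theorems \ref{thB} and \ref{thC} give growth at all large times, for an open set and for a set of full conditional measure. We are not aware of an earlier result of either kind for an autonomous Hamiltonian equation of Schr\"odinger type.
\end{remark}

\begin{remark}
In Theorem \ref{thB}(i) and Theorem \ref{thC}, the exponent $\delta$ depends on the datum and may be very small. We make no genericity claim for $s\le1$ or for large data. The method needs a zero mode carrying positive mass, so it does not apply on the plane.
\end{remark}

Here is the mechanism. The system \eqref{res} consists of two Szeg\H o equations, for the positive and the negative frequencies, which share the zero mode. We place the negative frequencies near a stable traveling wave. This wave forces the zero mode, which in turn can compress a peak made of positive frequencies at an exponential rate. Indefinite compression requires one real condition on the phase of the peak.

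A single solution of \eqref{eq} produces a whole curve $\xi\mapsto G(\tau,\xi,\cdot)$ of solutions of \eqref{res}, and a curve meets a set of codimension one in a stable way. If the peak has width $w$ at the crossing point, it has roughly the same width on an interval of length $w$ in $\xi$. This interval contributes about $w\cdot w^{1-2s}$ to the square of the norm, which explains the condition $s>1$. Since \eqref{res} is scale invariant, a crossing may occur at any amplitude, in particular far in the tail of $\widehat U_0$. This gives density, and the Borel--Cantelli lemma gives the almost sure statement.

Several ideas come from earlier work. Compression driven by the zero mode appears in \cite{X14,T}, and a carrier wave of negative frequency is used to produce it in \cite{C26a}. We follow \cite{GG15} in conjugating by the unitary flow of the Lax pair, and \cite{GG20} in detecting growth through projections on eigenvectors of the Hankel operator. The shooting argument is that of Wa\.zewski \cite{W}. Creating instability by a small addition at high frequency is an idea of \cite{H}. The proof of Theorem \ref{thA} follows the strategy of \cite{HN,KP,HPTV,X17}. The new points are the crossing result for the coupled system (Proposition \ref{propcross}), which tolerates arbitrary small perturbations in $H^{1/2}(\T)$, and its use to obtain open, dense and almost sure cascades.

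\subsection{Structure of the paper}
Section 2 contains the notation and the equation for the profile. In Section 3, we reduce this equation to the resonant system and estimate the high frequencies in $x$. Section 4 is devoted to the resonant system and to the crossing result. The four theorems are proved in Section 5. The Appendix contains a lemma on Hankel operators.

\section{Preliminaries}
\subsection{Notation}
The circle $\T=\R/2\pi\Z$ carries the measure $dy/2\pi$. We write $z=e^{iy}$, $u=\sum u_kz^k$ and $\|u\|_{H^s_y}^2=\sum\jb k^{2s}|u_k|^2$. The inner product $(f|g)$ of $L^2(\T)$ is linear in $f$. The symbol $\|\cdot\|$ denotes the norm of $L^2(\T)$ or the operator norm, and $\Pi$ is the projector onto $L^2_+=\{u:u_k=0\text{ for }k<0\}$. The Fourier transform in $x$ is unitary. We fix $\varphi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$.

Sobolev spaces without a subscript are taken on $\R\times\T$. The inequality $\|f\|_{L^\infty(\R)}^2\le2\|f\|_{L^2}\|f'\|_{L^2}$, applied to each Fourier coefficient, gives
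\begin{equation}\label{emb}
H^1\subset C_b(\R;H^{1/2}_y),\qquad H^2\subset C_b(\R;H^{3/2}_y)\cap C^1_b(\R;H_y^{1/2}).
\end{equation}
We also use the algebra norm $\|V\|_\cW:=\sup_\xi\sum_k|V_k(\xi)|$. It is invariant under $e^{it|D_y|}$, and $\|V\|_{L^\infty}\le\|V\|_\cW\le C\|V\|_{H^2}$.

\subsection{The equation for the profile}
For $t>0$, let $\cS_t:=e^{-i\partial_\xi^2/(4t)}e^{-it|D_y|}$, which is unitary on every $H^n$. The formula for the Schr\"odinger kernel gives
\begin{equation}\label{fact}
U(t,x,y)=(2it)^{-1/2}e^{ix^2/(4t)}\,\big(\cS_tV(t)\big)\Big(\frac x{2t},y\Big).
\end{equation}
Hence \eqref{eq} is equivalent to $i\partial_tV=\cN^t[V]$, where $\cN^t[V]=\cN^t[V,V,V]$ and
\[
\cN^t[V_1,V_2,V_3]:=\frac1{2t}\,\cS_t^{-1}\big(\cS_tV_1\,\overline{\cS_tV_2}\,\cS_tV_3\big).
\]
By \eqref{fact} for $t\ge1$ and the Sobolev embedding for $t\le1$,
\begin{equation}\label{disp}
\|e^{it\cA}f\|_{L^\infty}\le C(1+t)^{-1/2}\|f\|_{\Sigma^2},\qquad t\ge0 .
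\end{equation}
For $N\ge3$, $\Sigma^N$ is an algebra preserved by $e^{it\cA}$. Thus \eqref{eq} is locally well-posed in $\Sigma^N$, with continuous dependence. Small solutions exist on $[0,1]$ and satisfy $\|V(t)-V(0)\|_{\Sigma^N}\le C_N\|U_0\|_{\Sigma^N}^3$ there. The same holds backward from $t=1$.

\subsection{Norms}
We call \emph{tame} the norms $\|V\|_{H^n}$ with $n\in\mathbb N$, the norms $\|\jb\xi^rV\|_{L^2}$ with $r\ge0$, and their sums.

\begin{lemma}
For every tame norm $\|\cdot\|_*$ and every $t>0$,
\begin{equation}\label{tame}
\|\cN^t[V_1,V_2,V_3]\|_*\le\frac{C_*}t\sum_{\{j,k,l\}=\{1,2,3\}}\|V_j\|_*\|\cS_tV_k\|_{L^\infty}\|\cS_tV_l\|_{L^\infty}.
\end{equation}
In particular, solutions of \eqref{eq} satisfy
\begin{equation}\label{gron}
\|\partial_tV\|_*\le C_*\|U\|_{L^\infty}^2\|V\|_*,\qquad \|V(t)\|_*\le\|V(0)\|_*\exp\Big(C_*\int_0^t\|U(t')\|_{L^\infty}^2dt'\Big).
\end{equation}
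\end{lemma}
\begin{proof}
We use the standard inequality $\|fg\|_{H^r}\le C(\|f\|_{H^r}\|g\|_{L^\infty}+\|f\|_{L^\infty}\|g\|_{H^r})$, $r\ge0$. For the $H^n$ norm, apply it in the variables $(\xi,y)$. For the weighted norm, return to the variable $x$ and apply it on $\R_x$ for each $y$. In both cases, $\|U\|_{L^\infty}^2=\|\cS_tV\|_{L^\infty}^2/(2t)$ by \eqref{fact}. The propagation of an additional tame norm follows by approximation with Schwartz data.
\end{proof}

\section{Structure of the nonlinearity}
\subsection{The fast oscillations}
Define
\[
\cC^t(V):=e^{it|D_y|}\Big(\big|e^{-it|D_y|}V\big|^2e^{-it|D_y|}V\Big),\qquad \cP^t(V):=\int_0^t\big(\cC^{t'}(V)-\cR(V)\big)dt' .
\]
The map $\cC^t$ is $2\pi$-periodic in $t$ with mean $\cR$, so $\cP^t$ is periodic too. Consequently the trilinear maps associated with $\cC^t$, $\cR$ and $\cP^t$ are bounded on $\cW$, and in every tame norm they are bounded, uniformly in $t$, by
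\begin{equation}\label{tame2}
C_*\sum_{\{j,k,l\}=\{1,2,3\}}\|V_j\|_*\|V_k\|_\cW\|V_l\|_\cW .
\end{equation}
Since $|e^{ix^2/(4t)}-1|\le|x|t^{-1/2}$ and $H^2$, $H^3$ are algebras, we have for $t\ge1$
\begin{equation}\label{HN}
\|\cS_tV-e^{-it|D_y|}V\|_{H^2}\le Ct^{-1/2}\|V\|_{H^3},\qquad
\Big\|\cN^t[V]-\frac1{2t}\cC^t(V)\Big\|_{H^2}\le Ct^{-3/2}\|V\|_{H^3}^3 .
\end{equation}

\begin{proposition}\label{propnf}
Suppose that $i\partial_tV=\cN^t[V]$ and $\|V(t)\|_{H^3}\le C\eps t^{1/100}$ on $[1,T]$, with $\eps\le1$. Set $W:=V+\frac i{2t}\cP^t(V)$ and $\tau:=\frac12\log t$. Then, with constants independent of $T$,
\begin{equation}\label{nf}
\|W-V\|_{H^2}\le C\eps^3t^{-1/2},\qquad \|i\partial_\tau W-\cR(W)\|_{H^2}\le C\eps^3e^{-2\tau/3}.
\end{equation}
\end{proposition}
\begin{proof}
We have $\|W-V\|_{H^2}\le Ct^{-1}\|V\|_{H^2}^3$, and
\[
i\partial_tW-\frac{\cR(W)}{2t}=\Big(\cN^t[V]-\frac{\cC^t(V)}{2t}\Big)+\frac{\cR(V)-\cR(W)}{2t}+\frac{\cP^t(V)}{2t^2}-\frac{d\cP^t(V)\,\partial_tV}{2t}.
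\]
By \eqref{HN} and $\|\partial_tV\|_{H^2}\le Ct^{-1}\|V\|_{H^2}^3$, each term is $O(\eps^3t^{-4/3})$ in $H^2$. Finally, $\partial_\tau=2t\partial_t$.
\end{proof}

\subsection{The high frequency estimate}
High frequencies in $x$ leave the bulk of the solution quickly, and their profile changes very little on polynomial time scales.

\begin{lemma}\label{lemhigh}
Let $U$ be a global solution with $\eps=\|U_0\|_{\Sigma^3}\le1$ and $\|U(t)\|_{L^\infty}\le C\eps(1+t)^{-1/2}$. For $r>0$ and $R,T\ge1$,
\[
\|V(T)-V(0)\|_{L^2(\xi\ge R)}\le C_rR^{-r-1}T^{C_r\eps^2}\|\jb\xi^rV(0)\|_{L^2}.
\]
\end{lemma}
\begin{proof}
Put $L=\|\jb\xi^rV(0)\|_{L^2}$ and $f=|U|^2U$. Constants may depend on $r$. By \eqref{gron},
\begin{equation}\label{duh}
\int_0^T\|\jb{D_x}^rf\|_{L^2}\,dt\le CLT^{C\eps^2},\qquad \int_0^T\|f\|_{L^2_xH^1_y}\,dt\le CT^{C\eps^2}.
\end{equation}
By duality, we must estimate $\int_0^T\!\int f\,\overline w$, where $w=e^{it\cA}g$, $\|g\|_{L^2}=1$, and $\widehat g$ is supported in $\xi\ge R$. Write $U=U^\flat+U^\sharp$ with $U^\flat=\varphi(8D_x/R)U$, and expand $f$. The frequencies of $U^\flat$ lie in $[-R/4,R/4]$, so the term with three factors $U^\flat$ contributes zero.

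\emph{At least two factors $U^\sharp$.} Interpolation between $L^2$ and $\Sigma^3$ gives $\|(1-\varphi(8\xi/R))V\|_{\Sigma^2}\le CR^{-1}\|V\|_{\Sigma^3}$. By \eqref{disp} and \eqref{gron}, these terms are bounded by
\[
C\int_0^T\|U^\sharp\|_{L^2}\|U^\sharp\|_{L^\infty}\|U\|_{L^\infty}dt\le CLR^{-r-1}\int_0^T\eps^2(1+t)^{-1+C\eps^2}dt\le CLR^{-r-1}T^{C\eps^2}.
\]

\emph{Exactly one factor $U^\sharp$.} Only its frequencies $|\xi|\ge R/2$ contribute, so we may replace it by $U^+:=\mathbf 1_{|D_x|\ge R/2}U$. These terms are bounded by $\|U^\flat U^+\|_{L^2}\|U^\flat w\|_{L^2}$, with norms on $[0,T]\times\R\times\T$.

If the Fourier supports of $g_1,g_2\in L^2(\R)$ are at distance at least $R/4$, then
\[
\|e^{it\partial_x^2}g_1\,e^{it\partial_x^2}g_2\|_{L^2(\R^2)}\le CR^{-1/2}\|g_1\|_{L^2}\|g_2\|_{L^2}.
\]
This classical bilinear estimate follows from Plancherel's theorem and the change of variables $(\xi_1,\xi_2)\mapsto(\xi_1+\xi_2,\xi_1^2+\xi_2^2)$, whose Jacobian is $2|\xi_1-\xi_2|$. For functions of $(x,y)$ with the same separation in $\xi$, we use $\|f_1f_2\|_{L^2_y}\le C\|f_1\|_{H^1_y}\|f_2\|_{L^2_y}$ and expand these two norms in Fourier series. This yields
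\[
\|e^{it\cA}g_1\,e^{it\cA}g_2\|_{L^2(\R^2\times\T)}\le CR^{-1/2}\|g_1\|_{L^2_xH^1_y}\|g_2\|_{L^2}.
\]
Duhamel's formula, Minkowski's inequality and \eqref{duh} now give
\[
\|U^\flat w\|_{L^2}\le CR^{-1/2}T^{C\eps^2},\qquad \|U^\flat U^+\|_{L^2}\le CLR^{-r-1/2}T^{C\eps^2}.\qedhere
\]
\end{proof}

\section{The resonant system}
In this section $u$ is a function on $\T$, and a dot denotes $\partial_\tau$. We write
\[
u(y)=a+v_+(y)+v_-(-y),\qquad a=u_0,\qquad v_\pm=\sum_{k\ge1}u_{\pm k}z^k,
\]
and we set
\[
p_\pm:=a+v_\pm\in L^2_+,\qquad q_\pm:=\|v_\pm\|^2,\qquad \beta_\pm:=(|v_\pm|^2v_\pm|1).
\]

\begin{lemma}
The system \eqref{res} is equivalent to
\begin{equation}\label{pp}
i\dot p_\pm=\Pi(|p_\pm|^2p_\pm)+2q_\mp p_\pm+\beta_\mp .
\end{equation}
In particular,
\begin{equation}\label{aa}
i\dot a=|a|^2a+2(q_++q_-)a+\beta_++\beta_- .
\end{equation}
It conserves $Q:=\|u\|^2=|a|^2+q_++q_-$ and
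\begin{equation}\label{ham}
\mathcal H:=\|p_-\|_{L^4}^4+4(|a|^2+q_-)q_++4\operatorname{Re}(\bar a\beta_+)+\|v_+\|_{L^4}^4 .
\end{equation}
\end{lemma}
\begin{proof}
We recall the computation of the resonances from \cite{GG12b}. The coefficient $\cR(u)_{k_4}$ is the sum of $u_{k_1}\bar u_{k_2}u_{k_3}$ over $k_1+k_3=k_2+k_4$ and $|k_1|+|k_3|=|k_2|+|k_4|$. In terms of positive and negative parts, these conditions say $k_1^\pm+k_3^\pm=k_2^\pm+k_4^\pm$. If one of these two sums vanishes, then all $k_j$ are $\ge0$ or all are $\le0$. Otherwise $\{k_1,k_3\}=\{k_2,k_4\}$, and this pair consists of a positive and a negative integer. Therefore
\[
\cR(u)_{\pm k}=(|p_\pm|^2p_\pm)_k+2q_\mp u_{\pm k}\quad(k>0),\qquad \cR(u)_0=\sum_\pm(|p_\pm|^2p_\pm|1)-|a|^2a .
\]
Since $(|p_\pm|^2p_\pm|1)=|a|^2a+2q_\pm a+\beta_\pm$, we obtain \eqref{pp} and \eqref{aa}. The real quantity
\[
(\cR(u)|u)=\|p_+\|_{L^4}^4+\|p_-\|_{L^4}^4-|a|^4+4q_+q_-
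\]
equals $\mathcal H$, and $\cR=\frac12\partial_{\bar u}\mathcal H$. This gives the two conservation laws.
\end{proof}

\subsection{Lax pairs}
For $p\in L^2_+\cap H^{1/2}_y$, the antilinear Hankel operator $K_p$ on $L^2_+$ is defined by $K_ph=\Pi(\bar zp\bar h)$. Its matrix is $(p_{j+k+1})_{j,k\ge0}$. Hence $(K_pf|h)=(K_ph|f)$, the operator $K_p^2$ is linear and nonnegative, $\|K_p\|\le\|p\|_{H^{1/2}_y}$, and $K_p$ does not depend on $p_0$. With $a=p_0$ and $v=p-a$, a comparison of Fourier coefficients gives
\begin{equation}\label{id1}
\Pi|p|^2=K_p^21+\bar ap=\|p\|^2+zK_pp .
\end{equation}
Applying this to $v$ and to $p$, we get
\begin{equation}\label{id2}
\|v\|^2=\|K_p1\|^2,\qquad (|v|^2v|1)=(K_p^2v|1),\qquad \|p\|_{L^4}^4=\|p\|^4+2\|K_pp\|^2 .
\end{equation}
For $p\in H^{3/2}_y\cap L^2_+$, let $T_{|p|^2}h=\Pi(|p|^2h)$. We use the identity of G\'erard and Grellier \cite{GG12},
\begin{equation}\label{GGid}
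K_{\Pi(|p|^2p)}=T_{|p|^2}K_p+K_pT_{|p|^2}-K_p^3 .
\end{equation}
To check it, note that the $(j,k)$ entry on the left is the sum of $p_{n_1}\bar p_{n_2}p_{n_3}$ over $n_1-n_2+n_3=j+k+1$. The three operators on the right collect the terms with $n_3>k$, with $n_1>j$, and with both. At least one of these two inequalities always holds.

We write $K_\pm=K_{p_\pm}$ and define
\[
\|u\|_\cG:=\|u\|+\Tr|K_+|+\Tr|K_-| .
\]
The trace norm of a matrix bounds the sum of the moduli of the entries on any diagonal, and it is bounded by the sum of the norms of the columns. Thus
\begin{equation}\label{Gnorm}
\sum_k|u_k|\le2\|u\|_\cG\le C\|u\|_{H^{3/2}_y}.
\end{equation}

\begin{lemma}\label{lemlax}
Let $u\in C^1([0,\tau];H^{3/2}_y)$ solve $i\dot u=\cR(u)+f$. Then
\[
\|u(\tau)\|_\cG\le\|u(0)\|_\cG+\int_0^\tau\|f(\tau')\|_\cG\,d\tau' .
\]
Let $\cU_\pm$ be the unitary operators on $L^2_+$ defined by
\[
i\dot\cU_\pm=B_\pm\cU_\pm,\qquad\cU_\pm(0)=I,\qquad B_\pm:=T_{|p_\pm|^2}-\tfrac12K_\pm^2+q_\mp .
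\]
If $f=0$, then $K_\pm(\tau)=\cU_\pm(\tau)K_\pm(0)\cU_\pm(\tau)^*$.
\end{lemma}
\begin{proof}
The constant $\beta_\mp$ in \eqref{pp} has zero Hankel operator. By \eqref{GGid}, $i\dot K_\pm=B_\pm K_\pm+K_\pm B_\pm+K_\pm(f)$, where $K_\pm(f)$ are the two Hankel operators of $f$. As $K_\pm$ is antilinear, $\partial_\tau(\cU_\pm^*K_\pm\cU_\pm)=-i\,\cU_\pm^*K_\pm(f)\cU_\pm$. Also $\partial_\tau\|u\|\le\|f\|$, because $(\cR(u)|u)$ is real.
\end{proof}

So \eqref{res} conserves $\|u\|_\cG$. By \eqref{Gnorm} and the product estimates, it has a global continuous flow on $H^{3/2}_y$, and on $H^n(\R\times\T)$ for $n\ge2$. If $u(\tau)$ is a solution, so is $\rho\,u(\rho^2\tau)$ for every $\rho>0$.

\subsection{The equations in the moving frame}
For a solution of \eqref{res}, define
\[
\Lambda_\pm:=K_\pm(0)^2,\qquad\be_\pm:=\cU_\pm^*1,\qquad\bp_\pm:=\cU_\pm^*p_\pm,\qquad\bv:=\cU_+^*v_+=\bp_+-a\be_+ .
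\]
By \eqref{id2},
\begin{equation}\label{coef}
a=(\bp_-|\be_-),\qquad q_+=\|\bv\|^2=(\Lambda_+\be_+|\be_+),\qquad\beta_+=(\bv|\Lambda_+\be_+).
\end{equation}

\begin{lemma}
With $\bD:=\frac12\Lambda_++Q-q_+$, we have
\begin{align}
i\dot\bp_\pm&=(\tfrac12\Lambda_\pm+q_\mp)\bp_\pm+\beta_\mp\be_\pm,& i\dot\be_\pm&=-(\tfrac12\Lambda_\pm+q_\mp)\be_\pm-\bar a\bp_\pm,\label{fr1}\\
i\dot\bv&=\bD\bv+(a\Lambda_+-2q_+a-\beta_+)\be_+,& i\dot\be_+&=-\bD\be_+-\bar a\bv .\label{fr2}
\end{align}
\end{lemma}
\begin{proof}
We have $i\partial_\tau\cU_\pm^*=-\cU_\pm^*B_\pm$. The first equation in \eqref{fr1} follows from \eqref{pp}. The second follows from $T_{|p_\pm|^2}1=K_\pm^21+\bar ap_\pm$, which is \eqref{id1}. To get \eqref{fr2}, substitute $\bp_+=\bv+a\be_+$, and use \eqref{aa} and $q_-+|a|^2=Q-q_+$.
\end{proof}

\subsection{Paths crossing the cascade}
For $0<\sigma<1$, put $b=\sqrt{1-\sigma^4}$ and consider the segment
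\begin{equation}\label{Gamma}
\Gamma_\vartheta:=\frac1{1-\sqrt{2/3}\,\bar z}+(\vartheta+i\sqrt3)\,\frac{\sigma^4z}{1-bz},\qquad|\vartheta|\le\sigma .
\end{equation}
A \emph{crossing path} is a map $g\in C(J;H^{3/2}_y)\cap C^1(J;H^{1/2}_y)$, defined on a compact interval $J=[\xi_-,\xi_+]$, such that
\[
\|g(\xi)-\Gamma_{\vartheta(\xi)}\|_{H^{1/2}_y}\le\sigma^4\qquad(\xi\in J)
\]
for some function $\vartheta:J\to[-\sigma,\sigma]$ with $\vartheta(\xi_\pm)=\pm\sigma$.

\begin{proposition}\label{propcross}
There are absolute constants $\sigma_0,C_1>0$ with the following property. Let $\sigma\le\sigma_0$, let $g$ be a crossing path, and let $u(\tau,\xi)$ solve \eqref{res} with $u(0,\xi)=g(\xi)$. Then there is $\xi_0\in J$ such that, for all $\tau\ge0$,
\begin{align}
\|u(\tau,\xi_0)\|_{H^s_y}&\ge c\,e^{(2s-1)\tau}&&\text{if }s>\tfrac12,\label{gr1}\\
\|u(\tau)\|_{L^2(J;H^s_y)}&\ge c\,e^{(2\sqrt3(s-1)-C_1\sigma)\tau}&&\text{if }1<s\le2.\label{gr2}
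\end{align}
The constant $c>0$ depends on $s$, $\sigma$ and $g$.
\end{proposition}

\begin{proof}
The constants in $O(\cdot)$ and the constants $C$ below are absolute, and $\sigma$ is small.

For $\Gamma_\vartheta$, both Hankel operators have rank one. The singular value of $K_+$ is $|\vartheta+i\sqrt3|$, with unit vector $\sigma^2/(1-bz)$. The singular value of $K_-$ is $\sqrt6$, with vector $p_-$, and $\|p_-\|^2=3$. By Lemma \ref{lemlax}, the largest singular values $\lambda$ of $K_+$ and $\mu$ of $K_-$ for $u(\tau,\xi)$ are independent of $\tau$, and
\[
\lambda^2=3+O(\sigma^2),\qquad\mu^2=6+O(\sigma^4).
\]
All the other singular values are at most $\sigma^4$. Moreover $Q=3+O(\sigma^4)$.

Let $\phi_0$ be a unit eigenvector of $\Lambda_+$ for $\lambda^2$, and let $\phi=\cU_+\phi_0$, so that $K_+^2\phi=\lambda^2\phi$. Define
\[
\eta:=(1|\phi)=(\be_+|\phi_0),\qquad\chi:=(v_+|\phi)=(\bv|\phi_0),\qquad\zeta=X+iY:=\frac{\bar a\chi}\eta .
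\]
By Lemma \ref{lemhankel}, $\eta$ never vanishes. The quantities $|\eta|$ and $\zeta$ can be expressed through the spectral projector of $K_+^2$ for $\lambda^2$, so they are continuous in $(\tau,\xi)$. Up to a phase, $\phi_0=\sigma^2/(1-bz)+O(\sigma^4)$ in $L^2$. Hence $\eta(0)=\sigma^2+O(\sigma^4)$ and $\chi(0)=(\vartheta+i\sqrt3)b\sigma^2+O(\sigma^4)$. Since $a(0)=1+O(\sigma^4)$,
\begin{equation}\label{init}
|\eta(0)|\le\tfrac32\sigma^2,\qquad\zeta(0)=\vartheta(\xi)+i\sqrt3+O(\sigma^2).
\end{equation}

\medskip\noindent\textbf{Step 1. The negative frequencies are stable.} We claim that, at any time when $|\eta|\le2\sigma^2$,
\begin{equation}\label{back}
q_++|\beta_+|=O(\sigma^4),\quad|a|^2=1+O(\sigma^2),\quad q_-=2+O(\sigma^2),\quad\beta_-=4a+O(\sigma^2).
\end{equation}
By \eqref{id2}, $q_+=\|K_+1\|^2\le\lambda^2|\eta|^2+\sigma^8$, $|\beta_+|\le\lambda q_+$, and $\|v_+\|_{L^4}^4\le q_+^2+2\lambda^2q_+$. All three are $O(\sigma^4)$, both at the time considered and at time $0$. The conservation of $Q$ and of \eqref{ham}, together with \eqref{id2}, then gives
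\[
\|p_-\|^2=3+O(\sigma^4),\qquad\|K_-p_-\|^2=18+O(\sigma^4)=\mu^2\|p_-\|^2+O(\sigma^4).
\]
Let $\phi_-$ be a unit eigenvector of $K_-^2$ for $\mu^2$. By the last relation and the spectral gap, the component of $p_-$ orthogonal to $\phi_-$ is $O(\sigma^2)$. With $\theta=|(1|\phi_-)|^2$, we obtain
\[
|a|^2=|(p_-|1)|^2=3\theta+O(\sigma^2),\qquad q_-=\|K_-1\|^2=6\theta+O(\sigma^4).
\]
The sum of these numbers is $\|p_-\|^2$, so $\theta=\frac13+O(\sigma^2)$. Finally, $\beta_-=(K_-^2p_-|1)-aq_-=(6-2)a+O(\sigma^2)$. This proves \eqref{back}.

\medskip\noindent\textbf{Step 2. Shooting.} With $D=\frac12\lambda^2+Q-q_+$, the equations \eqref{fr2} give
\[
i\dot\eta=-(D+\zeta)\eta,\qquad i\dot\chi=D\chi+(a\lambda^2-2q_+a-\beta_+)\eta .
\]
Suppose that $|\eta|\le2\sigma^2$. By \eqref{aa} and \eqref{back}, $i\dot a=\Omega a$ with $\Omega=9+O(\sigma^2)$, while $2D=9+O(\sigma^2)$. This equality of frequencies is the reason for the constants in \eqref{Gamma}. By \eqref{hk1}, we also have $|\zeta|=\sqrt3+O(\sigma^2)$. Therefore
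\[
i\dot\zeta=(2D-\bar\Omega)\zeta+\zeta^2+\lambda^2|a|^2-\bar a(2q_+a+\beta_+)=\zeta^2+3+O(\sigma^2),
\]
and so
\begin{equation}\label{XY}
\dot X=2XY+O(\sigma^2),\qquad\partial_\tau\log|\eta|=-Y .
\end{equation}

Let $\tau_*(\xi)\in(0,\infty]$ be the first time at which $|X|=2\sigma$ or $|\eta|=2\sigma^2$. On $[0,\tau_*)$, the value of $|\zeta|$, \eqref{init} and continuity give $Y=\sqrt3+O(\sigma^2)$. Thus $|\eta|$ decreases, and $\partial_\tau|X|\ge|X|$ whenever $|X|\ge\sigma/2$. If $\tau_*<\infty$, it follows that $X$ reaches $2\sigma$ or $-2\sigma$ transversally, while $|\eta|\le\frac32\sigma^2$.

Consequently, the sets
\[
J_\pm=\{\xi\in J:\ \tau_*(\xi)<\infty,\ X(\tau_*(\xi),\xi)=\pm2\sigma\}
\]
are disjoint and open in $J$. By \eqref{init}, $\xi_\pm\in J_\pm$. Since $J$ is connected, there is $\xi_0$ with $\tau_*(\xi_0)=\infty$. By \eqref{XY},
\begin{equation}\label{eta0}
|\eta(\tau,\xi_0)|\le\tfrac32\sigma^2e^{-(\sqrt3-C\sigma^2)\tau}\qquad(\tau\ge0).
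\end{equation}
The inequality \eqref{hk2}, in which $\kappa=1+O(\sigma^4)$, now proves \eqref{gr1}.

\medskip\noindent\textbf{Step 3. Separation of nearby trajectories.} Let $u$ and $\tilde u$ be two of our solutions, and let $d=\|\tilde u(0)-u(0)\|_{H^{1/2}_y}$. Suppose that $|\eta|,|\tilde\eta|\le2\sigma^2$ on $[0,\tau]$. We claim that
\begin{equation}\label{sep}
|\tilde\eta(\tau)|\le|\eta(\tau)|+Cd\,e^{(\sqrt3+C\sigma)\tau}.
\end{equation}
Write $\Delta f=\tilde f-f$. Let $\PP$ be the orthogonal projector onto $\phi_0$, and $\PP^\perp=I-\PP$. Set
\[
A_1=\lambda\|\PP\Delta\be_+\|+\|\PP\Delta\bv\|,\quad A_2=\|\PP^\perp\Delta\bv\|+\|\Delta\bp_-\|,\quad A_3=\|\PP^\perp\Delta\be_+\|+\|\Delta\be_-\|,
\]
and $\cE=d+\sigma^2(A_1+A_2+A_3)$. We have $\|\Delta\Lambda_\pm\|+\|\Delta\PP\|+|\Delta Q|\le Cd$. By Step 1, $\|\bv\|+\|\Lambda_+\be_+\|=O(\sigma^2)$ for both solutions. Hence \eqref{coef} implies
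\[
|\Delta q_+|+|\Delta\beta_+|+\sigma^2|\Delta a|+\|\Delta\bD\|\le C\cE .
\]
Subtract the equations \eqref{fr1} and \eqref{fr2} for the two solutions. In \eqref{fr2}, the difference $\Delta a$ only multiplies $\bv$, $\Lambda_+\be_+$ or $q_+\be_+$, which are $O(\sigma^2)$. In the equation for $\be_-$, we write $\bar a\bp_-=(\be_-|\bp_-)\bp_-$. We find
\begin{align*}
i\partial_\tau\Delta\be_+&=-\bD\,\Delta\be_+-\bar a\,\Delta\bv+O(\cE),\\
i\partial_\tau\Delta\bv&=\bD\,\Delta\bv+a\Lambda_+\Delta\be_++O(\cE),\\
i\partial_\tau\Delta\bp_-&=(\tfrac12\Lambda_-+q_+)\Delta\bp_-+O(\cE),\\
i\partial_\tau\Delta\be_-&=-\big(\tfrac12\Lambda_-+q_++(\,\cdot\,|\bp_-)\bp_-\big)\Delta\be_-+O(\|\Delta\bp_-\|+\cE).
\end{align*}
The first operator on each right-hand side is self-adjoint. The operators $\bD$ and $\Lambda_+$ commute with $\PP$, and $\|\Lambda_+\PP^\perp\|\le\sigma^8$. Therefore
\[
\dot A_1\le|a|\lambda A_1+C\cE,\qquad\dot A_2\le C\cE,\qquad\dot A_3\le CA_2+C\cE .
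\]
The function $A=A_1+A_2+\sigma A_3$ satisfies $\cE\le d+\sigma A$, so
\[
\dot A\le(\sqrt3+C\sigma)A+Cd,\qquad A(0)\le Cd .
\]
Since $|\tilde\eta|=\|\tilde\PP\tilde\be_+\|\le|\eta|+\|\PP\Delta\be_+\|+Cd$, Gronwall's inequality gives \eqref{sep}.

\medskip\noindent\textbf{Step 4. Integration in $\xi$.} Fix $\tau\ge0$. The path $g$ is Lipschitz in $H^{1/2}_y$. Thus, if $\xi\in J$ and
\begin{equation}\label{window}
|\xi-\xi_0|\le c\,e^{-(2\sqrt3+C\sigma)\tau}
\end{equation}
with $c=c(g,\sigma)$ small, then the last term in \eqref{sep}, for $u(\cdot,\xi_0)$ and $u(\cdot,\xi)$, is at most $\frac14\sigma^2e^{-\sqrt3\tau}$ on $[0,\tau]$. By \eqref{eta0} and continuity, $|\eta(\cdot,\xi)|\le\frac74\sigma^2$ on $[0,\tau]$, and
\[
|\eta(\tau,\xi)|\le2\sigma^2e^{-(\sqrt3-C\sigma^2)\tau}.
\]
We apply \eqref{hk2} and integrate over \eqref{window}. For $1<s\le2$, this gives
\[
\int_J\|u(\tau,\xi)\|_{H^s_y}^2\,d\xi\ge c\,\exp\Big(\big(2\sqrt3(2s-1)-2\sqrt3-C\sigma\big)\tau\Big),
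\]
which is \eqref{gr2}.
\end{proof}

\section{Proof of the main results}
Throughout this section, $\tau=\frac12\log t$.

\subsection{Modified scattering}
\begin{proof}[Proof of Theorem \ref{thA}]
The solution exists on $[0,1]$, where $\|V(t)\|_{\Sigma^3}\le C\eps$. Suppose that $\|U(t)\|_{L^\infty}\le C_0\eps(1+t)^{-1/2}$ on $[0,T]$, with $C_0$ to be chosen. If $\eps_0$ is small in terms of $C_0$, then \eqref{gron} gives $\|V(t)\|_{\Sigma^3}\le C\eps t^{1/100}$ on $[1,T]$, with $C$ independent of $C_0$. So Proposition \ref{propnf} applies.

We use Lemma \ref{lemlax} for $W(\cdot,\xi)$ and each $\xi$. By \eqref{emb}, \eqref{nf} and \eqref{Gnorm},
\[
\|W(t)\|_\cW\le2\sup_\xi\|W(t,\xi)\|_\cG\le C\eps .
\]
Then \eqref{HN} and \eqref{nf} give $\|\cS_tV(t)\|_{L^\infty}\le C\eps$. By \eqref{fact}, $\|U(t)\|_{L^\infty}\le C\eps(1+t)^{-1/2}$, again with $C$ independent of $C_0$. Choosing $C_0=2C$ closes the bootstrap. Global existence and \eqref{decay} follow from \eqref{gron}.

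We now regard $W$ as a function of $\tau$. For $\tau_1>0$, let $G^{\tau_1}$ solve \eqref{res} in $H^2$ with $G^{\tau_1}(\tau_1)=W(\tau_1)$. The conservation of the $\cG$ norm gives $\|G^{\tau_1}\|_\cW\le C\eps$ at all times. Put $F=G^{\tau_1}-W$. By the algebra property of $\cW$ and by \eqref{tame2},
\begin{align*}
\|\partial_\tau F\|_\cW&\le C\eps^2\|F\|_\cW+C\eps^3e^{-2\tau/3},\\
\|\partial_\tau F\|_{H^2}&\le C\eps^2\|F\|_{H^2}+C\eps\|W\|_{H^2}\|F\|_\cW+C\eps^3e^{-2\tau/3},
\end{align*}
where $\|W\|_{H^2}\le C\eps e^{\tau/50}$. Integrating backward from $F(\tau_1)=0$, we obtain successively
\begin{equation}\label{FF}
\|F(\tau)\|_\cW\le C\eps^3e^{-2\tau/3},\qquad\|F(\tau)\|_{H^2}\le C\eps^3e^{-\tau/2}\qquad(0\le\tau\le\tau_1).
\end{equation}
For $\tau_2>\tau_1$, the first bound and Gronwall's inequality give
\[
\|G^{\tau_2}(\tau)-G^{\tau_1}(\tau)\|_\cW\le C\eps^3e^{(C\eps^2-2/3)\tau_1}\qquad(0\le\tau\le\tau_1).
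\]
So $G^{\tau_1}$ converges in $\cW$, locally uniformly in time, to a solution $G$ of \eqref{res}. The second bound in \eqref{FF} passes to the limit. Thus $G$ is locally bounded in $H^2$, and the equation shows that $G\in C^1([0,\infty);H^2)$. Together with \eqref{nf}, this proves \eqref{scat}.
\end{proof}

\subsection{Generic cascades}
Since the norms increase with $s$, it suffices to treat $1<s\le2$. Fix such an $s$, and choose $\sigma\le\sigma_0$ with $2\sqrt3(s-1)-C_1\sigma\ge3(s-1)$. With $\psi$ as in \eqref{random}, let
\[
\Upsilon(\xi):=\psi(\xi)\Gamma_{-\sigma}+\psi(\xi-1)\Gamma_\sigma\ \in C_c^\infty(\R\times\T).
\]
On $[0,1]$ we have $\Upsilon(\xi)=\Gamma_{\vartheta(\xi)}$, where $\vartheta(\xi)=\sigma(\psi(\xi-1)-\psi(\xi))$ goes from $-\sigma$ to $\sigma$.

By \eqref{scat} and \eqref{emb}, there is an absolute constant $C_2$ such that
\[
\sup_\xi\|V(t,\xi)-G(\tau,\xi)\|_{H^{1/2}_y}\le C_2\|U_0\|_{\Sigma^3}^3\,t^{-1/4}\qquad(t\ge1).
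\]
This leads to a criterion for growth which only involves a finite time.

\begin{lemma}\label{lemcrit}
Let $\|U_0\|_{\Sigma^3}<\eps_0$. Suppose that, for some $T\ge1$, $\rho>0$ and $n\in\Z$,
\begin{equation}\label{crit}
\sup_{n\le\xi\le n+1}\|V(T,\xi)-\rho\,\Upsilon(\xi-n)\|_{H^{1/2}_y}+C_2\|U_0\|_{\Sigma^3}^3\,T^{-1/4}<\sigma^4\rho .
\end{equation}
Then \eqref{cascade} holds with $\delta=(s-1)\rho^2$. For fixed $T,\rho,n$, the condition \eqref{crit} is open in $U_0\in\Sigma^3$.
\end{lemma}
\begin{proof}
By \eqref{crit} and \eqref{emb}, the map $\xi\mapsto\rho^{-1}G(\frac12\log T,\xi)$ is a crossing path on $[n,n+1]$. Scaling and \eqref{gr2} give, for $t\ge T$,
\[
\|G(\tau)\|_{L^2_\xi H^s_y}\ge c\,e^{3(s-1)\rho^2\tau}=c\,t^{\frac32(s-1)\rho^2}.
\]
Since $\|U(t)\|_{L^2_xH^s_y}=\|V(t)\|_{L^2_\xi H^s_y}$ and $s\le2$, \eqref{scat} gives the lower bound. Openness follows from the continuity of $U_0\mapsto V(T)$ in $\Sigma^3$.
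\end{proof}

For large $n$, the criterion can be read on the initial datum.

\begin{lemma}\label{lemtail}
Let $\alpha>\frac72$ and $M=\lceil8\alpha\rceil+2$. There is $\eps_\alpha\in(0,\eps_0]$ with the following property. If $\|U_0\|_{\Sigma^3}<\eps_\alpha$ and
\[
L:=\|\jb\xi^{\alpha-3/4}\widehat U_0\|_{L^2}+\|\widehat U_0\|_{H^M}<\infty,
\]
then, for $n\ge2$ and $T=n^{5\alpha}$,
\[
\sup_{\xi\ge n}\|V(T,\xi)-\widehat U_0(\xi)\|_{H^{1/2}_y}+C_2\|U_0\|_{\Sigma^3}^3\,T^{-1/4}\le C_\alpha(1+L)\,n^{-\alpha-1/16}.
\]
\end{lemma}
\begin{proof}
Let $\theta$ be a smooth function equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Put $F=\theta(\xi/n)(V(T)-V(0))$ and $\eps=\|U_0\|_{\Sigma^3}$. Lemma \ref{lemhigh}, with $r=\alpha-\frac34$ and $R=n/2$, and \eqref{gron} give
\[
\|F\|_{L^2}\le C_\alpha Ln^{-\alpha-1/4}T^{C_\alpha\eps^2},\qquad\|F\|_{H^M}\le C_\alpha LT^{C_\alpha\eps^2}.
\]
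Since $(\alpha+\frac14)/M\le\frac18$, interpolation yields $\|F\|_{H^1}\le C_\alpha Ln^{-\alpha-1/8+5\alpha C_\alpha\eps^2}$. Choose $\eps_\alpha$ with $5\alpha C_\alpha\eps_\alpha^2\le\frac1{16}$, and use \eqref{emb}. Finally, $T^{-1/4}\le n^{-\alpha-1/16}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
(i) Take $\alpha=N+1$, and let $\eps_N$ be the threshold given by Lemma \ref{lemtail} for this $\alpha$. Let $\mathcal O$ be the set of $U_0\in\Sigma^N$ with $\|U_0\|_{\Sigma^3}<\eps_N$ which satisfy \eqref{crit} for some $T,\rho,n$. By Lemma \ref{lemcrit}, $\mathcal O$ is open and its elements have a polynomial cascade.

To prove density, it is enough to approximate a datum with $\|U_0\|_{\Sigma^3}<\eps_N$ and $\widehat U_0\in C_c^\infty$. Define
\[
\widehat U_0^{\,n}(\xi):=\widehat U_0(\xi)+n^{-\alpha}\Upsilon(\xi-n).
\]
Then $U_0^n\to U_0$ in $\Sigma^N$, and the quantity $L$ of Lemma \ref{lemtail} is bounded uniformly in $n$. For large $n$, we have $\widehat U_0^{\,n}=n^{-\alpha}\Upsilon(\cdot-n)$ on $[n,n+1]$. With $\rho=n^{-\alpha}$ and $T=n^{5\alpha}$, the left side of \eqref{crit} is therefore $O(\rho\,n^{-1/16})$. So $U_0^n\in\mathcal O$ for large $n$.

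(ii) Take $\widehat U_0=\rho\Upsilon$, with $\rho$ chosen so that $\|U_0\|_{\Sigma^3}=\eps/2$. The ratio $\rho/\eps$ depends only on $s$. By the local theory, the left side of \eqref{crit}, with $T=1$ and $n=0$, is $O(\eps^3)$. For small $\eps$, \eqref{crit} thus holds at $U_0$, and hence in a neighborhood of $U_0$. In that neighborhood, $\delta=(s-1)\rho^2=c_s\eps^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
Let $\eps_\alpha$ be given by Lemma \ref{lemtail}. It does not depend on $s$. The quantity $L$ associated with $U_0^\omega$ is almost surely finite, because its second moment is bounded by $C\sum_n\jb n^{-3/2}$.

The random functions $h_n=\sum_kg_{n,k}c_kz^k$ are independent and identically distributed. Since no $c_k$ vanishes, their law charges every ball of $H^{1/2}_y$. So the events
\[
E_n=\Big\{\|h_n-\Gamma_{-\sigma}\|_{H^{1/2}_y}<\tfrac12\sigma^4,\quad\|h_{n+1}-\Gamma_\sigma\|_{H^{1/2}_y}<\tfrac12\sigma^4\Big\},\qquad n=2,4,6,\dots,
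\]
are independent and have the same positive probability. By the Borel--Cantelli lemma, infinitely many of them occur almost surely.

For $\xi\in[n,n+1]$,
\[
\widehat{U_0^\omega}(\xi)=\jb n^{-\alpha}\psi(\xi-n)h_n+\jb{n+1}^{-\alpha}\psi(\xi-n-1)h_{n+1}.
\]
Take $\rho=\jb n^{-\alpha}$ and $T=n^{5\alpha}$. If $E_n$ occurs and $\|U_0^\omega\|_{\Sigma^3}<\eps_\alpha$, then Lemma \ref{lemtail} bounds the left side of \eqref{crit} by
\[
\rho\Big(\tfrac12\sigma^4+C_{\alpha,\sigma}\,n^{-1}+C_\alpha(1+L)\,n^{-1/16}\Big).
\]
This is less than $\sigma^4\rho$ for large $n$. By Lemma \ref{lemcrit}, there is almost surely a polynomial cascade for the fixed exponent $s$. Applying this to $s=1+1/j$, $j\ge1$, completes the proof.
\end{proof}

\subsection{Modified wave operators and the range $s>\frac12$}
\begin{proposition}\label{propwave}
Let $N\ge3$, and let $G$ solve \eqref{res} with $\eps:=\|G(0)\|_{\Sigma^{2N}}$ small enough. There is a solution of \eqref{eq} with $\|U_0\|_{\Sigma^N}\le C\eps$ and $\|V(t)-G(\tau)\|_{\Sigma^N}\le C\eps t^{-1/10}$ for $t\ge1$.
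\end{proposition}
\begin{proof}
Constants may depend on $N$. By Lemma \ref{lemlax} and \eqref{tame2}, $\|G\|_\cW\le C\eps$ and $\|G\|_{\Sigma^{2N}}\le\eps t^{C\eps^2}$. Define
\[
\widetilde V:=G-\frac i{2t}\cP^t(G),\qquad\mathcal D:=i\partial_t\widetilde V-\cN^t[\widetilde V].
\]
By \eqref{HN}, $\|\cS_t\widetilde V\|_{L^\infty}\le C\eps$. By \eqref{tame2}, both $i\partial_t\widetilde V-\frac1{2t}\cC^t(G)$ and $t^{-1}(\widetilde V-G)$ are $O(\eps^3t^{-2+C\eps^2})$ in $\Sigma^{2N}$. Hence \eqref{HN} and \eqref{tame} give
\[
\|\mathcal D\|_{L^2}\le C\eps^3t^{-3/2+C\eps^2},\qquad\|\mathcal D\|_{\Sigma^{2N}}\le C\eps^3t^{-1+C\eps^2}.
\]
For small $\eps$, we deduce $\|\mathcal D\|_{L^2}\le C\eps^3t^{-4/3}$ and, by interpolation, $\|\mathcal D\|_{\Sigma^N}\le C\eps^3t^{-6/5}$.

We look for $V=\widetilde V+F$, where $F\in C([1,\infty);\Sigma^N)$ is a fixed point of
\[
\Phi(F)(t):=i\int_t^\infty\Big(\cN^{t'}[\widetilde V+F]-\cN^{t'}[\widetilde V]-\mathcal D\Big)dt'
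\]
in the ball of radius $\eps$ for the norm
\[
\|F\|_{\mathcal X}:=\sup_{t\ge1}\big(t^{1/3}\|F(t)\|_{L^2}+t^{1/10}\|F(t)\|_{\Sigma^N}\big).
\]
Interpolation gives $\|\cS_tF\|_{L^\infty}\le C\|F\|_{H^{3/2}}\le Ct^{-1/5}\|F\|_{\mathcal X}$. For $F_1,F_2$ in the ball, put $F=F_1-F_2$ and $I=\cN^t[\widetilde V+F_1]-\cN^t[\widetilde V+F_2]$. H\"older's inequality and \eqref{tame} give
\[
\|I\|_{L^2}\le\frac{C\eps^2}t\|F\|_{L^2},\qquad\|I\|_{\Sigma^N}\le\frac{C\eps^2}t\Big(\|F\|_{\Sigma^N}+t^{C\eps^2}\|\cS_tF\|_{L^\infty}\Big).
\]
Thus $\|\Phi(F_1)-\Phi(F_2)\|_{\mathcal X}\le C\eps^2\|F_1-F_2\|_{\mathcal X}$. Also $\|\Phi(0)\|_{\mathcal X}\le C\eps^3$, so $\Phi$ is a contraction of the ball. The resulting solution satisfies $\|V(1)\|_{\Sigma^N}\le C\eps$, and the local theory extends it to $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thD}]
Take $\sigma=\sigma_0$ and apply Proposition \ref{propcross} to the crossing path $\vartheta\mapsto\Gamma_\vartheta$. We obtain $\vartheta_0$ such that the solution $u$ of \eqref{res} with datum $\Gamma_{\vartheta_0}$ satisfies \eqref{gr1}. Let $G(0,\xi)=\rho\,\varphi(\xi)\Gamma_{\vartheta_0}$ with $\rho>0$ small. For $|\xi|\le1$ we have $G(\tau,\xi)=\rho\,u(\rho^2\tau)$, so
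\[
\|G(\tau)\|_{L^2_\xi H^s_y}\ge c\,t^{(s-1/2)\rho^2}.
\]
The solution given by Proposition \ref{propwave} therefore satisfies \eqref{cascade} for $\frac12<s\le N$, and hence for all $s>\frac12$. Its datum has norm $O(\rho)$ in $\Sigma^N$.
\end{proof}

\section{Appendix}
The following lemma shows that one Fourier coefficient of the first eigenvector of $K_p^2$ detects the concentration of $p$. The rest of the operator enters only through its norm.

\begin{lemma}\label{lemhankel}
Let $p\in L^2_+\cap H^{1/2}_y$, $K=K_p$ and $v=p-p_0$. Suppose that $K^2\phi=\lambda^2\phi$ with $\|\phi\|=1$ and $\lambda>0$, and that $\|Kf\|\le\nu\|f\|$ for all $f\perp\phi$, where $\nu\le\lambda/2$. Put $\eta=(1|\phi)$, $\chi=(v|\phi)$ and $\kappa=1+6\nu/\lambda$. Then $\eta\ne0$ and
\begin{equation}\label{hk1}
\big||\chi|-\lambda|\eta|\big|\le2\lambda|\eta|\big(|\eta|^2+\nu^2/\lambda^2\big).
\end{equation}
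If moreover $|\eta|^2\le\frac12$, then for every $s>\frac12$,
\begin{equation}\label{hk2}
\|p\|_{H^s_y}\ge c_s\lambda\,|\eta|^{-(2s-1)/\kappa}.
\end{equation}
\end{lemma}
\begin{proof}
The eigenvalue $\lambda^2$ is simple and $K$ is antilinear, so we may change the phase of $\phi$ to have $K\phi=\lambda\phi$. By symmetry, $K$ preserves $\phi^\perp$. Let $S$ be the multiplication by $z$ on $L^2_+$, so that $S^*K=KS$. For $n\ge1$, write
\[
S^n\phi=\gamma_n\phi+r_n,\qquad r_n\perp\phi,\qquad d_n:=\sum_{j<n}|\phi_j|^2=1-\|S^{*n}\phi\|^2 .
\]
Applying $K$ to the first identity, we get
\begin{equation}\label{shift}
S^{*n}\phi=\bar\gamma_n\phi+\lambda^{-1}Kr_n .
\end{equation}
Since $|\gamma_n|^2+\|r_n\|^2=1$, it follows that
\[
d_n=\|r_n\|^2-\lambda^{-2}\|Kr_n\|^2\ge\tfrac34\|r_n\|^2 .
\]
Now $d_1=|\eta|^2$. If $\eta=0$, then $r_1=0$ and $\phi$ is an eigenvector of $S$, which is impossible.

Next, $v=SK1$. By symmetry and \eqref{shift},
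\[
\chi=(K1|S^*\phi)=(KS^*\phi|1)=\lambda\gamma_1\bar\eta+\lambda^{-1}(K^2r_1|1).
\]
As $1-|\gamma_1|\le\|r_1\|^2\le\frac43|\eta|^2$ and $\|K^2r_1\|\le\nu^2\|r_1\|$, this proves \eqref{hk1}.

To prove \eqref{hk2}, keep the first $n$ Fourier coefficients in \eqref{shift}. This gives
\[
d_{2n}-d_n\le\big(\sqrt{d_n}+\lambda^{-1}\nu\|r_n\|\big)^2\le(1+2\nu/\lambda)^2d_n ,
\]
so $d_{2n}\le2(1+2\nu/\lambda)^2d_n\le2^\kappa d_n$. Hence $d_n\le n^\kappa|\eta|^2$ when $n$ is a power of $2$. Let $n$ be the largest power of $2$ with $n^\kappa|\eta|^2\le\frac12$. Then $n\ge\frac14|\eta|^{-2/\kappa}$. Bounding the norm of $KS^n$ by its Hilbert--Schmidt norm, we conclude that
\[
\frac{\lambda^2}2\le\lambda^2\|S^{*n}\phi\|^2=\|KS^n\phi\|^2\le\sum_{k>n}(k-n)|p_k|^2\le n^{1-2s}\|p\|_{H^s_y}^2 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{BOP} B\'enyi, \'A., Oh, T., Pocovnicu, O.: Wiener randomization on unbounded domains and an application to almost sure well-posedness of NLS. Excursions in Harmonic Analysis, Vol.~4, Birkh\"auser (2015), 3--25.
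\bibitem{B00} Bourgain, J.: Problems in Hamiltonian PDE's. Geom. Funct. Anal., Special Volume (2000), 32--56.
\bibitem{C23} Chen, X.: Existence of modified wave operators and infinite cascade result for a half wave Schr\"odinger equation on the plane. arXiv:2302.12067 (2023).
\bibitem{C26a} Chen, X.: Infinite cascades for the defocusing cubic half-wave equation on the torus. arXiv:2609.24930 (2026).
\bibitem{C26b} Chen, X.: Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus. arXiv:2611.24906 (2026).
\bibitem{CKSTT} Colliander, J., Keel, M., Staffilani, G., Takaoka, H., Tao, T.: Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. Invent. Math. 181 (2010), 39--113.
\bibitem{GG10} G\'erard, P., Grellier, S.: The cubic Szeg\H o equation. Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 761--810.
\bibitem{GG12} G\'erard, P., Grellier, S.: Invariant tori for the cubic Szeg\H o equation. Invent. Math. 187 (2012), 707--754.
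\bibitem{GG12b} G\'erard, P., Grellier, S.: Effective integrable dynamics for a certain nonlinear wave equation. Anal. PDE 5 (2012), 1139--1155.
\bibitem{GG15} G\'erard, P., Grellier, S.: An explicit formula for the cubic Szeg\H o equation. Trans. Amer. Math. Soc. 367 (2015), 2979--2995.
\bibitem{GG17} G\'erard, P., Grellier, S.: The cubic Szeg\H o equation and Hankel operators. Ast\'erisque 389 (2017).
\bibitem{GG20} G\'erard, P., Grellier, S.: On a damped Szeg\H o equation (with an appendix in collaboration with C.~Klein). SIAM J. Math. Anal. 52 (2020), 4391--4420.
\bibitem{GP} G\'erard, P., Pushnitski, A.: An inverse problem for Hankel operators and turbulent solutions of the cubic Szeg\H o equation on the line. arXiv:2202.03783 (2022).
\bibitem{H} Hani, Z.: Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations. Arch. Ration. Mech. Anal. 211 (2014), 929--964.
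\bibitem{HPTV} Hani, Z., Pausader, B., Tzvetkov, N., Visciglia, N.: Modified scattering for the cubic Schr\"odinger equation on product spaces and applications. Forum Math. Pi 3 (2015), e4.
\bibitem{HN} Hayashi, N., Naumkin, P.: Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations. Amer. J. Math. 120 (1998), 369--389.
\bibitem{KP} Kato, J., Pusateri, F.: A new proof of long-range scattering for critical nonlinear Schr\"odinger equations. Differential Integral Equations 24 (2011), 923--940.
\bibitem{LM} L\"uhrmann, J., Mendelson, D.: Random data Cauchy theory for nonlinear wave equations of power-type on $\R^3$. Comm. Partial Differential Equations 39 (2014), 2262--2283.
\bibitem{T} Thirouin, J.: Optimal bounds for the growth of Sobolev norms of solutions of a quadratic Szeg\H o equation. Trans. Amer. Math. Soc. 371 (2019), 3673--3690.
\bibitem{W} Wa\.zewski, T.: Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires. Ann. Soc. Polon. Math. 20 (1947), 279--313.
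\bibitem{X14} Xu, H.: Large-time blowup for a perturbation of the cubic Szeg\H o equation. Anal. PDE 7 (2014), 717--731.
\bibitem{X17} Xu, H.: Unbounded Sobolev trajectories and modified scattering theory for a wave guide nonlinear Schr\"odinger equation. Math. Z. 286 (2017), 443--489.
\end{thebibliography}
\end{document}
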